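\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{Chepoi}{Chepoi's Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{Effective bounds for the exceptional set in Littlewood's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the size of the set of pairs $(\alpha,\beta)$ with $n\|n\alpha\|\|n\beta\|\ge c$ for all $n\le N$, uniformly in $c$ and $N$. One consequence is that for every $\theta>0$ there is a $\lambda>0$ such that
$$\liminf_{n\to\infty}\,n\,(\log n)^{\lambda}\,\|n\alpha\|\|n\beta\|=0$$
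outside a countable union of sets, each of which is covered by $\exp((\log 1/\delta)^\theta)$ squares of side $\delta$ for all small $\delta$. The proof is effective and uses no ergodic theory.
\end{abstract}

\maketitle

\section{Introduction}

Write $\|\cdot\|$ for the distance to the nearest integer. Around 1930 Littlewood conjectured that
\begin{equation}\label{little}
\liminf_{n\to\infty} n\|n\alpha\|\|n\beta\|=0
\end{equation}
for all real numbers $\alpha$ and $\beta$. Einsiedler, Katok \& Lindenstrauss \cite{EKL} proved that the exceptional pairs form a countable union of sets of box dimension zero. So each of these sets is covered by $\delta^{-o(1)}$ squares of side $\delta$. Their proof classifies invariant measures of positive entropy. It gives no rate in \eqref{little}, and it does not distinguish between sets of dimension zero. Usuki \cite{Usuki} has used the same classification to count solutions, again outside a set of dimension zero.

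For most pairs there is room to spare. Gallagher \cite{Gallagher} showed that
\begin{equation}\label{littlelog}
\liminf_{n\to\infty} n\,(\log n)^\lambda\|n\alpha\|\|n\beta\|=0
\end{equation}
holds almost everywhere with $\lambda=2$. On the other hand, Badziahin \cite{Badziahin} showed that for $\lambda>1$ it fails on a set of full dimension. Badziahin \& Velani \cite{BV} conjecture that it never fails when $\lambda<1$.

The situation is similar for the mixed conjecture of de Mathan \& Teuli\'e \cite{MT}, where $\|n\beta\|$ is replaced by the $p$-adic norm $|n|_p$. There the dimension zero theorem is due to Einsiedler \& Kleinbock \cite{EKl}, and the analogue of Gallagher's theorem to Bugeaud, Haynes \& Velani \cite{BHV}. Recently Badziahin, Pavlenkov \& Zorin \cite{BPZ} proved that the mixed exceptional set, if non-empty, has positive Hausdorff measure for the gauge $1/\log(1/\delta)$. They propose to approach both conjectures by improving the lower and upper bounds for the exceptional sets until they become incompatible.

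This paper concerns the upper bound in Littlewood's problem. We show that the exceptional set is far smaller than dimension zero requires, even if a power of the logarithm is inserted.

\begin{theorem}\label{T1}
For every $\theta>0$ there is a $\lambda>0$ with the following property. The pairs $(\alpha,\beta)$ for which \eqref{littlelog} fails form a countable union of sets, each of which is covered by at most
$$\exp\big((\log 1/\delta)^\theta\big)$$
squares of side $\delta$, for all sufficiently small $\delta$.
\end{theorem}

In particular, the set of exceptions to \eqref{little} is null for every gauge $\exp(-(\log1/\delta)^\theta)$. Theorem \ref{T1} follows from our main result, which involves only finitely many denominators. Put
$$\E(c,N):=\{(\alpha,\beta)\in[0,1]^2:\ n\|n\alpha\|\|n\beta\|\ge c\ \text{ for } 1\le n\le N\}.$$

\begin{theorem}\label{T2}
There is an effectively computable absolute constant $C$ such that, for $0<c\le1/2$ and $N\ge16$, the set $\E(c,N)$ is covered by at most
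$$\exp\exp\Big(C(\log\log N)^{4/5}+C\sqrt{\log(1/c)\,\log\log N}\Big)$$
squares of side $1/N$.
\end{theorem}

Section \ref{related} gives applications to continued fractions, to a mixed conjecture from \cite{BHV}, and to a statement valid for all pairs. It ends with some open problems.

\section{Theorem \ref{T2} $\Rightarrow$ Theorem \ref{T1}}\label{deduce}

Take $\lambda:=(\theta/2C)^2$. By periodicity it is enough to treat pairs in $[0,1]^2$. If \eqref{littlelog} fails, then $\alpha$ and $\beta$ are irrational, so $\|n\alpha\|\|n\beta\|$ never vanishes. Hence, for some integer $k\ge2$, the pair belongs to
$$\bigcap_{N\ge16}\E\big(k^{-1}(\log N)^{-\lambda},N\big).$$
By Theorem \ref{T2} this set is covered by $\exp((\log N)^{\theta/2+o(1)})$ squares of side $1/N$ as $N\to\infty$. Now put $N=\lceil1/\delta\rceil$. \qed

\section{Proof of main result}

Theorem \ref{T2} reduces to counting lattices that have no short vector along a large piece of their diagonal orbit. Suppose that there are too many, and choose one at random. To each polygon $P$ in the plane of diagonal matrices we attach the entropy $F(P)$ of the part of the orbit above $P$.

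We prove two restrictions on $F$. Lemma \ref{parallel} is a finite version of the exclusion of exceptional returns in \cite{EKL}. Lemma \ref{crossing} is a finite version of the commutator, or high entropy, argument of Einsiedler \& Katok \cite{EKa}. It says that lines along which $F$ increases cannot cross if they belong to non-commuting root groups. When the entropy is small these lines may be very sparse, and it is not clear that any of them cross. We overcome this by a topological argument. We cover a region by polygons whose sides are such lines, and show that the nerve of the cover is systolic in the sense of \cite{JS}. This forces the total entropy to be small.

\subsection{Preliminaries}

We use three large absolute constants $K_0$, $M$ and $A$, chosen in this order, with $M$ an integer. Implied constants are absolute and effective. Until $A$ is fixed, at the end of \S\ref{finish}, they do not depend on it.

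Let $\mathfrak a:=\{t\in\R^3:t_1+t_2+t_3=0\}$. For $t\in\mathfrak a$ put
$$t_{ij}:=t_i-t_j,\qquad |t|:=\max_{i,j}t_{ij},\qquad a_t:=\operatorname{diag}(e^{t_1},e^{t_2},e^{t_3}).$$
The closed ball $B(t,r)$ for this norm is a regular hexagon. For a non-empty compact set $P\subset\mathfrak a$, let $h_{ij}(P):=\max_{t\in P}t_{ij}$. The \emph{hull} of $P$ is $\{t:t_{ij}\le h_{ij}(P)\text{ for all }i,j\}$, and a \emph{polygon} is a set equal to its hull. For a real $3\times3$ matrix $X$ put
$$|X|_P:=\max_i\sum_j|X_{ij}|\,e^{h_{ij}(P)}.$$
This norm is submultiplicative and depends only on the hull of $P$. For a single point $t$, the norm $|X|_t$ is the operator norm of $a_tXa_{-t}$ on $\R^3$ with the supremum norm. We have
$$|X|_{P\cup P'}\le|X|_P+|X|_{P'},\qquad |X|_P\le3\max_{t\in P}|X|_t,\qquad |X|_{t'}\le e^{|t-t'|}|X|_t,$$
and $|g^{-1}|_P\ll|g|_P^2$ for $g\in\SL_3(\R)$. The letter $g$ always denotes an element of $\SL_3(\R)$. Lattices have covolume one, and their vectors are measured in the supremum norm.

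Let $K\ge K_0$ and $\eta:=K^{-10}$. A lattice $x\subset\R^3$ is \emph{bounded at $t$} if every non-zero vector of $a_tx$ has length at least $1/K$. By Minkowski's second theorem, $a_tx$ has a basis whose lengths have product $O(1)$. If $x$ is bounded at $t$, then each of these lengths is $O(K^2)$. This gives the following uniqueness property.
\begin{itemize}
\item[(U)] If $x$ is bounded at $t$, $gx=g'x$, and $|g-\Id|_t,\,|g'-\Id|_t\le K^{-5}$, then $g=g'$.
\end{itemize}
Indeed, $a_tg^{-1}g'a_{-t}$ preserves $a_tx$ and moves each basis vector by less than $1/K$.

A \emph{$P$-partition} of a finite set of lattices is formed as follows. Choose a member $x$, called a centre, and let its \emph{cell} consist of all members $gx$ with $|g-\Id|_P\le\eta/4$. Remove this cell and repeat. Then:
\begin{itemize}
\item[(C1)] If $x$ and $y$ lie in one cell, then $y=gx$ with $|g-\Id|_P\le\eta$.
\item[(C2)] For any lattice $x$ and $Y\ge1$, the set $\{gx:|g|_P\le Y\}$ meets at most $(KY)^{O(1)}$ cells.
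\end{itemize}
The first statement is immediate. In the second, the relevant centres are $g_kx$ with $|g_k|_P\le2Y$, and $|g_k-g_l|_P\gg\eta/Y^2$ for $k\ne l$. So the bound follows by comparing volumes in a normed space of dimension nine.

For $r\ge1$, consider all $B(0,r)$-partitions of finite sets of lattices that are bounded at every point of $B(0,2Mr)$. Let $\Lambda(r)$ be the logarithm of the largest possible number of cells, or $0$ if there are no such lattices. Each such lattice is $g\Z^3$ with $|g|_{B(0,r)}\ll K^2e^r$. Hence (C2) gives
\begin{equation}\label{trivial}
\Lambda(r)\ll r+\log K.
\end{equation}
Most of our work goes into improving this. Put
$$\Psi(K,T):=(\log T)^{4/5}+\sqrt{\log K\,\log T}.$$

\begin{proposition}\label{main}
If $K_0\le K\le T$ and $1\le r\le T$, then $\Lambda(r)\le\exp(O(\Psi(K,T)))$.
\end{proposition}

\subsection{Proposition \ref{main} $\Rightarrow$ Theorem \ref{T2}}

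We state the reduction in a form that will be used again in Section \ref{related}.

\begin{lemma}\label{ray}
Let $T:=\frac13\log N$ and suppose that $K_0\le K\le T$. Consider a finite set of matrices $W$ with determinant $\pm1$ and entries in $[-1,1]$, such that each $W\Z^3$ is bounded on the triangle $t_1,t_2\ge0$, $t_1+t_2\le\log N$. This set can be divided into $\exp\exp(O(\Psi(K,T)))$ classes so that, for $W$ and $W'$ in one class, $g=W'W^{-1}$ satisfies $|g_{13}|,|g_{23}|\le\eta/N$.
\end{lemma}

\begin{proof}
Put $t(\tau):=(\tau,\tau,-2\tau)$. For $0\le\tau\le T$ the ball $B(t(\tau),\tau)$ lies in the triangle. We may assume that $T\ge2M$, since otherwise a subdivision into $K^{O(1)}$ boxes suffices. Let $\tau_1:=2M$ and $\tau_{k+1}:=\min\{T,(1+\frac1{6M})\tau_k\}$, and stop on reaching $T$. This takes $O(\log T)$ steps. The ball $B_k:=B(t(\tau_k),\tau_k/2M)$ contains $t(\tau_{k+1})$, and a $B_k$-partition of our lattices has at most $\exp\Lambda(\tau_k/2M)$ cells.

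First divide the matrices into $K^{O(1)}$ boxes within which $|W'W^{-1}-\Id|_{t(\tau_1)}\le\eta$. Then subdivide according to the cell for each $B_k$. By Proposition \ref{main}, the number of classes is as stated. Within a class, (C1), (U) and induction on $k$ give $|W'W^{-1}-\Id|_{B_k}\le\eta$ for every $k$. Evaluating at $t(T)$ proves the lemma.
\end{proof}

In proving Theorem \ref{T2} we may suppose that $N$ is large and $c\ge1/\log N$, as otherwise the bound is trivial. Take $K:=\max\{K_0,c^{-1/3}\}$, and attach to $(\alpha,\beta)\in\E(c,N)$ the matrix
$$W_{\alpha,\beta}:=\begin{pmatrix}1&0&\alpha\\0&1&\beta\\0&0&1\end{pmatrix}.$$
Let $t$ lie in the triangle. Suppose that a non-zero vector $(e^{t_1}(n\alpha-k),e^{t_2}(n\beta-l),e^{t_3}n)$ has length less than $1/K$. Then $0<|n|<N$, and multiplying the coordinates gives $|n|\|n\alpha\|\|n\beta\|<c$. This is impossible, so Lemma \ref{ray} applies. Here $g_{13}=\alpha'-\alpha$ and $g_{23}=\beta'-\beta$. Thus the lemma bounds the cardinality of every $\frac1{2N}$-separated subset of $\E(c,N)$, and Theorem \ref{T2} follows.

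\subsection{The entropy of a polygon}\label{setup}

We now begin the proof of Proposition \ref{main}. Let
$$\eps:=\max\big\{(\log T)^{-1/5},\,(\log K/\log T)^{1/2}\big\}\le1.$$
Choose $R\in[1,T]$ so that $\Lambda(R)R^{-\eps}$ is at least half its supremum on $[1,T]$, and put $L:=\Lambda(R)$. Then
\begin{equation}\label{record}
\Lambda(r)\le2(r/R)^\eps L\qquad(1\le r\le T).
\end{equation}
Let $\delta_1,\dots,\delta_4$ be, in turn, the largest powers of $1/2$ such that
\begin{equation}\label{scales}
\delta_1^\eps\le\frac1A,\qquad \delta_2^\eps\le\delta_1^3,\qquad \delta_3^\eps\le\delta_2^6,\qquad \delta_4^\eps\le\frac{\delta_3^5}{K^A\log T}.
\end{equation}
Note that $\delta_k\le\delta_k^\eps$. We will show that
\begin{equation}\label{goal}
L\le\delta_4^{-10}\log T.
\end{equation}
Assume from now on that \eqref{goal} is false, and put
$$D:=\delta_4R,\qquad E:=\delta_4^{-7}\log T.$$
Then $E\le\delta_4^3L$. Also, \eqref{trivial} gives $L\ll T$ and $D\ge\delta_4^{-8}\log T$.

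Let $\Omega:=B(0,MR)$. A \emph{grid point} is a point $t$ with all $t_{ij}\in D\Z$. A \emph{grid polygon} is a polygon $P\subset\Omega$ with all $h_{ij}(P)\in D\Z$. There are $O(\delta_4^{-6})$ grid polygons.

Let $S_0$ be the set of the $e^L$ centres of a partition attaining $\Lambda(R)$. For each polygon $P\subset\Omega$ fix a $P$-partition of $S_0$, taking the partition into singletons when $P=B(0,R)$. Classify each $x\in S_0$ by the integer parts of the logarithms of the sizes of its cells, for all grid polygons. There are at most $(1+L)^{O(\delta_4^{-6})}\le e^{E-1}$ classes. Let $S$ be a largest class, and let $x$ be a uniformly random member of $S$.

Write $H$ for Shannon entropy and $I$ for mutual information; see \cite{CT} for their basic properties. Define $F(P)$ to be the entropy of the $P$-cell of $x$. The value of $F$ on a union of polygons means its value on the hull. We have
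\begin{equation}\label{big}
F(B(0,R))\ge L-E.
\end{equation}
Suppose that $P$ is a grid polygon and that $k$ is the integer part recorded for it. Then at most $e^{L-k}$ cells meet $S$, and each has probability at most $e^{k-L+E}$. Hence $L-k-E\le F(P)\le L-k$, and so
\begin{equation}\label{uniform}
\text{at most $e^{F(P)+E}$ cells meet $S$, each with probability at most $e^{-F(P)+E}$.}
\end{equation}

\begin{lemma}\label{glue}
Let $P_0,P,P'\subset\Omega$ be polygons.
\begin{enumerate}
\item[(i)] If $P\subset P'$, then $F(P)\le F(P')+O(E)$.
\item[(ii)] If $P_0\subset P\cap P'$, then $F(P\cup P')+F(P_0)\le F(P)+F(P')+O(E)$.
\item[(iii)] If $P\subset B(t,\delta R)$ with $t\in\Omega$ and $\delta_4\le\delta\le1/2$, then $F(P)\ll\delta^\eps L$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (C1) and (C2), the cell for a polygon determines the cell for a smaller polygon up to $K^{O(1)}$ possibilities. This gives (i).

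In (ii), suppose that two lattices share both a $P$-cell and a $P'$-cell. By (U), the two matrices supplied by (C1) coincide, so this matrix has $|g-\Id|_{P\cup P'}\le2\eta$. Hence the two cells together determine the cell for the hull up to $K^{O(1)}$ possibilities. Each separately determines the $P_0$-cell in the same sense. Now (ii) follows from the submodularity of entropy.

In (iii), the lattices of $a_tS_0$ are bounded on $B(0,2M\delta R)$. So a $B(t,\delta R)$-partition has at most $e^{\Lambda(\delta R)}$ cells, and we apply \eqref{record}.
\end{proof}

\subsection{Nearly parallel polygons}

Part (ii) of Lemma \ref{glue} requires the polygons to meet. For long polygons that run side by side, the arithmetic of $\SL_3(\Z)$ removes this requirement.

\begin{lemma}\label{parallel}
Let $P,P'\subset\Omega$ be polygons that both meet $B(0,R)$. Suppose that there are points $q\in P\cap\partial\Omega$ and $q'\in P'\cap\partial\Omega$ with $|q-q'|\le R$. If $M$ is large enough, then
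$$F(P\cup P')\le F(P)+F(P')+O(E).$$
\end{lemma}

\begin{proof}
In this proof the implied constants do not depend on $M$. Fix $p\in P\cap B(0,R)$ and $x\in S$. If $y$ shares the $P$-cell and the $P'$-cell of $x$, then $y=gx=g'x$ with $|g-\Id|_P\le\eta$ and $|g'-\Id|_{P'}\le\eta$. So $g^{-1}g'$ belongs to
$$\Gamma:=\{\gamma\in\SL_3(\R):\ \gamma x=x,\ \ |\gamma|_p,|\gamma|_q\le e^{3R}\}.$$
If $y_1$ and $y_2$ give the same element of $\Gamma$, then $g_2g_1^{-1}=g_2'g_1'^{-1}$, and this matrix has norm $O(1)$ on $P\cup P'$. By (C2) it is therefore enough to prove that $\#\Gamma\ll R^2$.

Since $|q-p|\ge(M-1)R$, some coordinate of $q-p$, say the $k$-th, differs from both the others by at least $(M-1)R/2$. Put $t:=(p+q)/2$, replace $x$ by $a_tx$, and conjugate $\Gamma$ accordingly. Now $x$ is bounded on $B(0,MR)$. Every $\gamma\in\Gamma$ has entries at most $e^{3R}$ in modulus, and
$$|\gamma_{kj}|\le e^{3R-(M-1)R/4}\qquad(j\ne k).$$

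Consider the matrices $X$ of the form $\gamma\gamma'-\gamma'\gamma$ or $f(\gamma)$, where $\gamma,\gamma'\in\Gamma$ and $f$ is an integer polynomial of degree at most two with coefficients of size $e^{O(R)}$. They map $x$ into itself and have entries of size $e^{O(R)}$. For large $M$, any two of them satisfy
\begin{equation}\label{character}
|X_{kj}|\le e^{-MR/5}\quad(j\ne k),\qquad |(XX')_{kk}-X_{kk}X'_{kk}|\le e^{-MR/5}.
\end{equation}
We claim that $|X_{kk}|\le e^{-MR/10}$ implies $X=0$. Otherwise, apply $X$ to a short basis of $x$, and recall that $K\le e^R$. We obtain a non-zero $v\in x$ with $|v|\le e^{C_1R}$ and $|v_k|\le e^{(C_1-M/10)R}$, where $C_1$ is absolute. Contract the other two coordinates by $e^{-(C_1+2)R}$ and expand the $k$-th to compensate. If $M$ is large, the result has length less than $1/K$. This contradicts the boundedness of $x$ on $B(0,MR)$.

By the claim and \eqref{character}, the elements of $\Gamma$ commute. For the same reason their minimal polynomials over $\Q$ are irreducible: if $f_1(\gamma)f_2(\gamma)=0$, then one of the factors has a small $(k,k)$ entry and so vanishes. Thus any $\gamma\ne\Id$ in $\Gamma$ generates a cubic field. This field is its own centralizer in $\operatorname{End}(x\otimes\Q)$, so it contains $\Gamma$.

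Hence $\Gamma$ is trivial or consists of units of one cubic field, all of whose conjugates have modulus at most $3e^{3R}$. The logarithmic embedding of the unit group has kernel $\pm1$, and its image is a lattice of rank at most two. The non-zero vectors of this lattice have length $\gg1$, because only finitely many algebraic integers of degree at most three have all their conjugates of modulus at most $e$. It follows that $\#\Gamma\ll R^2$.
\end{proof}

The constant $M$ is now fixed.

\subsection{Crossings}

The next lemma says that a distribution on a porous set cannot be nearly invariant under many translations.

\begin{lemma}\label{porous}
Let $0<\sigma_0<\sigma_1$ and $G\ge1$. Let $Z\subset\R$ be finite. Suppose that, for every $\sigma\in[\sigma_0,\sigma_1]$, every interval of length $G\sigma$ contains a point at distance at least $3\sigma$ from $Z$. Let $y,z,z'$ be random variables with finitely many values, such that $y$ lies in a fixed interval of length $\sigma_1$, $z\in Z$, and $|z-z'-y|\le\sigma_0/16$. Then
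$$H(\lfloor y/\sigma_0\rfloor)\ll1+G^2\log\big(2+\log(\sigma_1/\sigma_0)\big)\,\big(I(y;z)+I(y;z')\big).$$
\end{lemma}

\begin{proof}
Let $k$ be the least integer with $2^{-k}\sigma_1<\sigma_0$. We define intervals $J_0\supset\dots\supset J_k$, depending on $y$ and containing it, such that $J_i$ has length at most $2^{-i}\sigma_1$. The first is the given interval. For $i<k$, condition on the value of $J_i$, put $\sigma:=2^{-i}\sigma_1$, and let $d$ be the conditional mean of $y$. Divide $J_i$ into the central piece $J_i\cap[d-\sigma/4,d+\sigma/4]$ and at most four other intervals of length at most $\sigma/2$. Let $J_{i+1}$ be the piece containing $y$.

Call a real number a cut if its distance from $Z$ is at least $3\sigma$. Let $\varphi(v)$ be the distance from $v$ to the largest cut not exceeding $v$, so that $0\le\varphi\le G\sigma$. Since $|z-(z'+d)|\le2\sigma$, there is no cut between $z$ and $z'+d$. Thus
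$$\varphi(z)-\varphi(z'+d)=z-z'-d.$$
Further conditioning on a non-central piece changes the mean of $y$ by at least $\sigma/4$. So it changes the mean of the right hand side by at least $\sigma/8$. It therefore changes the law of $z$ or of $z'$ by at least $1/(16G)$ in total variation. By Pinsker's inequality, the probability $\pi_i$ that $J_{i+1}$ is not central satisfies
$$\pi_i\ll G^2\big(I(J_{i+1};z\mid J_i)+I(J_{i+1};z'\mid J_i)\big).$$
Also $H(J_{i+1}\mid J_i)\ll\pi_i\log(k+1)+1/k$. Sum over $i$ and use the chain rule. The lemma follows because $J_k$ is a function of $y$ and determines $\lfloor y/\sigma_0\rfloor$ up to two possibilities.
\end{proof}

Put $b:=\delta_3R/16$.

\begin{lemma}\label{crossing}
Let $p$ be a grid point such that $B:=B(p,b)\subset\Omega$, and put
$$\mu_{kl}:=F\big(B\cap\{t_{kl}\le p_{kl}+b/4\}\big)-F\big(B\cap\{t_{kl}\le p_{kl}\}\big).$$
Then $\min\{\mu_{12},\mu_{23}\}\le\delta_3^2L$. The same holds after any permutation of the three indices.
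\end{lemma}

\begin{proof}
The setting is symmetric in the indices, so we need only prove the first statement. Take $p$ as the origin, applying $a_p$ to the lattices. Write $b=4mD$, where $m$ is an integer. For integers $0\le i,j,k\le4m$ with $k\le i+j$, let
$$\Pi(i,j,k):=B\cap\{t_{12}\le iD,\ t_{23}\le jD,\ t_{13}\le kD\}.$$
For this polygon $h_{12},h_{23},h_{13}$ equal $iD,jD,kD$, while $h_{21}=h_{32}=h_{31}=b$. For $0\le i<m$ put
$$f_i:=F(B\cap\{t_{12}\le(i+1)D\})-F(B\cap\{t_{12}\le iD\}),$$
and define $f'_j$ in the same way using $t_{23}$. Then $\sum f_i=\mu_{12}$ and $\sum f'_j=\mu_{23}$. The larger polygon in the definition of $f_i$ is the hull of the smaller one and a ball of radius $D$ that meets it. So Lemma \ref{glue} gives
\begin{equation}\label{atoms}
|f_i|,\ |f'_j|\ll\delta_4^\eps L.
\end{equation}

Fix $0\le i,j<m$. Write $\Pi_{d_1d_2d_3}:=\Pi(i+d_1,j+d_2,i+j+d_3)$, let $F_{d_1d_2d_3}$ be its entropy, and put
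$$I_1:=F_{200}+F_{022}-F_{222}-F_{000},\qquad I_2:=F_{020}+F_{202}-F_{222}-F_{000}.$$
In the first three steps we show that $I_1,I_2\ge-O(E)$ and that, for a large absolute constant $C_2$,
\begin{equation}\label{local}
\min\{f_i,f'_j\}\le O\big(K^{22}\log T\,(I_1+I_2+C_2E)\big).
\end{equation}

\smallskip\noindent\emph{Step 1: coordinates.}
For Steps 1 to 3, move the origin again, to the corner $t_{12}=iD$, $t_{23}=jD$ of $\Pi_{000}$. Let $\xi$ be the $\Pi_{000}$-cell of $x$, and fix a lattice $x_\xi$ in each such cell. Write $x=gx_\xi$ as in (C1). Factorize $g=g^-g^+$, where $g^-$ is lower triangular and
$$g^+=\begin{pmatrix}1&s&z\\0&1&u\\0&0&1\end{pmatrix}.$$
This factorization commutes with conjugation by $a_t$. Hence both factors are within $O(\eta)$ of $\Id$ in the norm of $\Pi_{000}$. In particular $s,u,z=O(\eta)$. Since $B$ and $\Pi_{000}$ have the same $h_{21},h_{32},h_{31}$, we even have $|g^--\Id|_B\ll\eta$. It follows that
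\begin{equation}\label{stillbounded}
\text{for $t\in B$, the lattice $a_tg^+x_\xi$ has no non-zero vector shorter than $1/(2K)$.}
\end{equation}

Put $w:=z-su$ and $\rho:=e^{-D}$. From now on $s,u,z,w$ denote these four numbers rounded down to multiples of $\rho^2$. If $\tilde x$ lies in the same cell $\xi$, then up to errors $O(\rho^2)$ the $(1,2)$, $(2,3)$ and $(1,3)$ entries of $\tilde g^+(g^+)^{-1}$ are
\begin{equation}\label{heis}
\tilde s-s,\qquad \tilde u-u,\qquad \tilde z-z-(\tilde s-s)u.
\end{equation}
The last of these also equals $\tilde w-w+\tilde s(\tilde u-u)+O(\rho^2)$.

On any polygon in $B$, the matrices $\tilde gg^{-1}$ and $\tilde g^+(g^+)^{-1}$ have comparable norms. So (C1), (C2), (U) and \eqref{heis} show that, in each column below, the cell of $x$ and the listed variables determine one another up to $K^{O(1)}$ possibilities:
$$\begin{array}{c|c|c|c|c|c}
\Pi_{200}&\Pi_{020}&\Pi_{202}&\Pi_{022}&\Pi_{222}&\Pi_{010}\\ \hline
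\xi,s&\xi,u&\xi,s,z&\xi,u,w&\xi,s,u,z&\xi,\lfloor u/\rho\rfloor
\end{array}$$
In the column for $\Pi_{222}$ we may replace $z$ by $w$. Consequently
\begin{equation}\label{info}
I(s;u,w\mid\xi)=I_1+O(E),\qquad I(u;s,z\mid\xi)=I_2+O(E).
\end{equation}
Moreover, Lemma \ref{glue}(ii) gives
\begin{equation}\label{increments}
F_{122}-F_{022}\ge f_i-O(E),\qquad H(\lfloor u/\rho\rfloor\mid\xi)=F_{010}-F_{000}+O(E)\ge f'_j-O(E).
\end{equation}

\smallskip\noindent\emph{Step 2: porosity.}
Fix $\xi$ and $s$, and let $Z$ be the set of values of $z$ that occur with them. Let $z\in Z$ come from a lattice $x$, and let $\rho^2\le\sigma\le K^{-11}$. Put $\tau:=K^{11}\sigma$, and define $t$ by $t_{12}=t_{13}=\log(1/\tau)$.

The lattice $a_tg^+x_\xi$ has a basis whose lengths have product $O(1)$. Expanding the determinant along the third row shows that some member $v$ has $|v_3|\gg|v|$. By \eqref{stillbounded}, $|v|\ll K^2$. We claim that $z^*:=z-\tau v_1/v_3$ is at distance at least $3\sigma$ from $Z$.

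Suppose instead that $\tilde z\in Z$ and $|\tilde z-z^*|<3\sigma$. By \eqref{heis}, the $(1,2)$, $(2,3)$ and $(1,3)$ entries of $a_t\tilde g^+(g^+)^{-1}a_{-t}$ are
$$O(K^{-11}),\qquad O(1),\qquad -v_1/v_3+O(K^{-11}).$$
This matrix therefore sends $v$ to a vector of $a_t\tilde g^+x_\xi$ with coordinates $O(K^{-9})$, $O(K^2)$, $O(K^2)$. Applying $\operatorname{diag}(K^7,K^{-7/2},K^{-7/2})$ gives a non-zero vector of length $O(K^{-3/2})$. The corresponding point of $\mathfrak a$ lies within $2mD+11\log K\le b$ of the centre of $B$. This contradicts \eqref{stillbounded} and proves the claim.

Since $|z^*-z|\ll K^{11}\sigma$, the set $Z$ satisfies the hypothesis of Lemma \ref{porous} for all $\sigma\in[\rho^2,K^{-11}]$, with $G\ll K^{11}$.

\smallskip\noindent\emph{Step 3: the commutator.}
Let $x'$ be a copy of $x$ that is conditionally independent of it given $(\xi,u,w)$. Denote its other coordinates by $s'$ and $z'$. Put $\omega:=(\xi,s,s')$ and $y:=(s-s')u$. Then
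$$z-z'=y+O(\rho^2).$$
By conditional independence, $I(s,s';u,w\mid\xi)\le2I(s;u,w\mid\xi)$. So \eqref{info} and \eqref{increments} give
\begin{equation}\label{lower}
H(\lfloor u/\rho\rfloor\mid\omega)\ge f'_j-2I_1-O(E).
\end{equation}
Also $I(s';x\mid\xi)=I(s;u,w\mid\xi)$. Hence, by the chain rule,
\begin{equation}\label{upper}
I(u;z\mid\omega)\le I(u;s,z\mid\xi)+I(u;s'\mid\xi,s,z)\le I_1+I_2+O(E).
\end{equation}
By symmetry the same bound holds for $z'$.

If $|s-s'|\le\rho$, then by \eqref{heis} and (C2) the lattice $x'$ lies in one of $K^{O(1)}$ cells for $\Pi_{122}$ determined by $x$. Given $x$, the probability of this is at most $K^{O(1)}e^{-F_{122}+E}$ divided by the probability of the value of $(\xi,u,w)$, by \eqref{uniform}. That triple takes at most $K^{O(1)}e^{F_{022}+E}$ values. Averaging over $x$ and using \eqref{increments}, we find that $|s-s'|\le\rho$ has probability at most $\exp(-f_i+O(E))$. Either $f_i\le O(E)$, and \eqref{local} holds, or this probability is at most $1/T$. In the second case these values of $\omega$ contribute $O(1)$ to the left side of \eqref{lower}, since $\lfloor u/\rho\rfloor$ takes $O(e^D)$ values and $D\le T$.

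For every other value of $\omega$, apply Lemma \ref{porous} to the conditional law. Take $\sigma_1=K^{-11}$, and let $\sigma_0$ be a large constant multiple of $\rho^2$. This is permitted by Step 2 and because $y=O(\eta^2)$. As $|s-s'|>\rho$, the integer $\lfloor y/\sigma_0\rfloor$ determines $\lfloor u/\rho\rfloor$ up to $O(1)$ possibilities. Therefore
$$H(\lfloor u/\rho\rfloor\mid\omega)\ll1+K^{22}\log T\,\big(I(u;z\mid\omega)+I(u;z'\mid\omega)\big).$$
Together with \eqref{lower} and \eqref{upper}, this proves \eqref{local}.

\smallskip\noindent\emph{Step 4: summation.}
Put $\Delta(i,j):=F(\Pi(i+2,j,i+j))-F(\Pi(i,j,i+j))$. Then $I_1=\Delta(i,j)-\Delta(i,j+2)$ and $\Delta\ge-O(E)$. So the sum of $I_1$ over $j$ is at most $\Delta(i,0)+\Delta(i,1)+O(E)$. Furthermore
$$\Delta(i,j)\le F(\Pi(i+2,j,i+j+2))-F(\Pi(i,j,i+j))+O(E),$$
and this telescopes in $i$. The same argument applies to $I_2$. Thus
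$$\sum_{0\le i,j<m}(I_1+I_2+C_2E)\ll F(B)+m^2E\ll L.$$
We may suppose that $\mu_{12}$ and $\mu_{23}$ are positive. Replace $f_i$ and $f'_j$ by their positive parts. By \eqref{atoms}, \eqref{local} and \eqref{scales},
$$\mu_{12}\,\mu_{23}\le\sum_{i,j}f_if'_j\ll\delta_4^\eps L\sum_{i,j}\min\{f_i,f'_j\}\ll\delta_4^\eps K^{22}(\log T)L^2\le\delta_3^5L^2.$$
This proves the lemma when $A$ is large.
\end{proof}

\subsection{An extremal cover}

Let $p_1,\dots,p_\nu$, where $\nu:=6M/\delta_1$, be points placed in order round $\partial\Omega$ at spacing $\delta_1R$, starting from a corner. For $k\le\nu$ put $Q_k^0:=B(p_k,\delta_1R)\cap\Omega$. Let $p_{\nu+1},p_{\nu+2},\dots$ list the points $t\in\Omega$ with all $t_{ij}\in\delta_2R\Z$. For $k>\nu$ put $Q_k^0:=B(p_k,\delta_2R)\cap\Omega$. In all there are $O(\delta_2^{-2})$ of these grid polygons, and they cover $\Omega$.

Let $\per(Q):=\sum_{i\ne j}h_{ij}(Q)$. For $Q\subset\Omega$ this lies between $0$ and $6MR$. Given polygons $Q_k$, call a triple $(j,k,l)$ of indices \emph{thick} if $Q_j\cap Q_k\cap Q_l$ contains a ball of radius $\delta_3R$. The indices need not be distinct. Choose grid polygons $Q_k\supset Q_k^0$ so as to maximize
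$$\sum_k\Big(\frac{\delta_2L}{R}\per(Q_k)-F(Q_k)\Big)+\delta_2^5L\cdot\#\{\text{thick triples}\}.$$
They have the following properties.
\begin{enumerate}
\item[(a)] $F(Q_k)\ll\delta_1^\eps L$ for $k\le\nu$, and $F(Q_k)\ll\delta_2^\eps L$ for $k>\nu$.
\item[(b)] If $Q\supset Q_k$ is a grid polygon, then $F(Q)-F(Q_k)\ge\delta_2L(\per(Q)-\per(Q_k))/R$.
\item[(c)] If a point of $\Omega$ is within $\delta_3R$ of each of $Q_j,Q_k,Q_l$, then $(j,k,l)$ is thick.
\end{enumerate}
For (a), replace $Q_k$ by $Q_k^0$. This destroys $O(\delta_2^{-4})$ thick triples, so $F(Q_k)\le F(Q_k^0)+O(\delta_2L)$. Now use Lemma \ref{glue}(iii). For (b), replace $Q_k$ by $Q$, which destroys no thick triple. For (c), take a grid point $p\in\Omega$ within $D$ of the given point. The polygon $B(p,2\delta_3R)\cap\Omega$ meets all three polygons and contains a ball of radius $\delta_3R$. Adjoin it to each of them and take hulls. By Lemma \ref{glue}, this raises their entropies by at most $O(\delta_3^\eps L)=O(\delta_2^6L)$. That is less than the gain $\delta_2^5L$ from a new thick triple, so the triple was already thick.

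\begin{lemma}\label{cycles}
There is no cyclic sequence of three, four or five of the $Q_k$ in which every two consecutive polygons meet but no three consecutive polygons have a common point.
\end{lemma}

\begin{proof}
Suppose that there is. Choose a point in each consecutive intersection so that the closed polygonal path through these points has least Euclidean length. By (c), consecutive points are more than $\delta_3R$ apart. A closed path turns through at least $360^\circ$ in total. So at some vertex $p$, the unit vectors $e$ and $e'$ pointing to the neighbouring vertices $v$ and $v'$ make an angle of at most $108^\circ$. Let $Q\ni v$ and $Q'\ni v'$ be the two polygons of the sequence that meet at $p$. Take $p$ as the origin, and let $V$ and $V'$ be their tangent cones there.

By minimality, every vector of $V\cap V'$ has non-positive inner product with $e+e'$. Hence the arc of directions from $e$ to $e'$ misses $V\cap V'$. This arc begins in $V$ and ends in $V'$, so it contains an open gap that lies in neither. The ends of the gap lie on lines $t_{ij}=0$, so its angle is exactly $60^\circ$. Permute the indices, and interchange $Q$ and $Q'$ if necessary. We may then assume that the gap is $\{t_{12}>0,\,t_{23}>0\}$, that $V$ contains its edge $t_{12}=0$, and that $V'$ contains its edge $t_{23}=0$. By convexity,
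$$h_{12}(Q)=0\qquad\text{and}\qquad h_{23}(Q')=0.$$
In particular, $p$ is a grid point.

The vector $e$ lies at most $48^\circ$ beyond the edge $t_{12}=0$ of the gap. Therefore
$$v_{23}\ge v_{13}\ge\frac{\sin12^\circ}{\sin12^\circ+\sin48^\circ}\,|v|>\frac{\delta_3R}{5}>b.$$
By (c), $Q\cap Q'$ contains a ball of radius $\delta_3R$. At its centre, $t_{21}$, $t_{32}$ and $t_{31}$ all exceed $b$. Thus $h_{ij}(Q)\ge b$ for all $i\ne j$ except $(i,j)=(1,2)$. With $B:=B(0,b)$, this says that $Q\supset B\cap\{t_{12}\le0\}$. In the same way $Q'\supset B\cap\{t_{23}\le0\}$. The hull of these two halves is $B$, so $B\subset\Omega$.

Let $Q^+$ be the hull of $Q$ and $B\cap\{t_{12}\le b/4\}$. By Lemma \ref{glue}(ii) and (b),
$$\mu_{12}\ge F(Q^+)-F(Q)-O(E)\ge\frac{\delta_2\delta_3L}{64}-O(E)>\delta_3^2L.$$
The same holds for $\mu_{23}$. This contradicts Lemma \ref{crossing}.
\end{proof}

\subsection{Proof of Proposition \ref{main}}\label{finish}

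We use the following part of \cite[Theorem 8.1]{Chepoi}. The clique complex of a graph has a simplex for every finite set of pairwise adjacent vertices.

\begin{Chepoi}
Let $\G$ be a connected graph with no induced cycle of length four or five, whose clique complex is simply connected. Then $\G$ is bridged: every cycle of length at least four has two vertices that are closer in $\G$ than they are along the cycle.
\end{Chepoi}

Let $\G$ be the graph on our indices in which $k$ and $l$ are adjacent when $Q_k$ meets $Q_l$. By Lemma \ref{cycles} it has no induced cycle of length four or five, and any three pairwise intersecting $Q_k$ have a common point. By Helly's theorem, its clique complex is then the nerve of the cover. By the nerve theorem for finite families of compact convex sets, this nerve is homotopy equivalent to $\Omega$. So $\G$ is bridged. We call the cycle $1,2,\dots,\nu$ the \emph{rim}.

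We claim that every $p\in B(0,R)$ lies in some $Q_k$ with $k$ at distance at most $\nu^2$ from the rim. Suppose that $p$ does not. Represent each edge $kl$ by a path of two segments from $p_k$ to $p_l$ through a point of $Q_k\cap Q_l$. For the edges of the rim use the segments of $\partial\Omega$. Every closed walk within distance $\nu^2$ of the rim then has a winding number about $p$, and the rim has winding number $\pm1$.

Take a cycle of length between $4$ and $\nu$ with non-zero winding number. A shortcut divides it into two shorter closed walks, and one of these has non-zero winding number. That walk contains a cycle with non-zero winding number. The new cycle is shorter than the old one and lies within distance $\nu$ of it. Starting from the rim, we reach a triangle in fewer than $\nu$ steps. But the three polygons of a triangle have a common point. Their union is then star-shaped and misses $p$, so the winding number is zero. This contradiction proves the claim.

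For each $k$ within distance $\nu^2$ of the rim, choose a shortest path from $k$ to the rim. Let $P_k$ be the hull of the polygons along this path. Then $P_k$ meets $\partial\Omega$. By (a), Lemma \ref{glue}(ii) and \eqref{scales},
$$F(P_k)\ll\delta_1^\eps L+\nu^2\delta_2^\eps L\ll L/A.$$
Keep only those $P_k$ that meet $B(0,R)$. By the claim, they cover $B(0,R)$.

Divide $\partial\Omega$ into $6M$ segments of length $R$, and assign each $P_k$ to a segment that it meets. The hull of the polygons assigned to one segment is the hull of at most six of them, one for each $h_{ij}$. By at most five applications of Lemma \ref{parallel}, its entropy is $O(L/A)$. There are at most $6M$ such hulls. Each meets the connected set $B(0,R)$, and together they cover it. So they can be ordered so that each, after the first, meets an earlier one. Lemma \ref{glue} now gives
$$F(B(0,R))\ll L/A.$$
For large $A$ this contradicts \eqref{big}. Fix such an $A$. We have proved \eqref{goal}.

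Finally, \eqref{scales} gives $\log(1/\delta_4)\ll\eps^{-4}+\eps^{-1}\log(K\log T)$. By \eqref{record} and \eqref{goal}, for $1\le r\le T$ we have
$$\Lambda(r)\le2T^\eps\delta_4^{-10}\log T\le\exp\Big(O\big(\eps\log T+\eps^{-4}+\eps^{-1}\log(K\log T)\big)\Big).$$
With our choice of $\eps$, the exponent is $O(\Psi(K,T))$. This proves Proposition \ref{main}, and hence Theorem \ref{T2}. \qed

\section{Related results and open problems}\label{related}

\subsection{Continued fractions}

The work of \cite{EKL} gives \eqref{little} when the partial quotients of $\alpha$ form a word of positive entropy. Much less suffices.

\begin{corollary}\label{cf}
Suppose that $(\alpha,\beta)$ violates \eqref{little}. Then the number of distinct blocks of $\ell$ consecutive partial quotients of $\alpha$ is at most
\begin{equation}\label{complexity}
\exp\exp\big(O((\log\ell)^{4/5})\big)\qquad(\ell\to\infty).
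\end{equation}
In particular, if this number exceeds $\exp(\ell^\theta)$ for some $\theta>0$ and infinitely many $\ell$, then \eqref{little} holds for every $\beta$.
\end{corollary}

\begin{proof}
We have $c:=\inf_n n\|n\alpha\|\|n\beta\|>0$, and the partial quotients $a_k$ of $\alpha$ are at most $1/c$. With $K:=\max\{K_0,c^{-1/3}\}$, the lattice $W_{\alpha,\beta}\Z^3$ is bounded on the whole cone $t_1,t_2\ge0$. Let $p_k/q_k$ be the convergents of $\alpha$. The image of the lattice under $\operatorname{diag}(q_k,1,1/q_k)$ is also bounded on the cone, and it has the basis matrix
$$W_k:=\begin{pmatrix}q_k(q_k\alpha-p_k)&0&q_k(q_{k-1}\alpha-p_{k-1})\\ \{q_k\beta\}&1&\{q_{k-1}\beta\}\\1&0&q_{k-1}/q_k\end{pmatrix}.$$
Apply Lemma \ref{ray} to any finite set of these matrices. If $W_k$ and $W_l$ lie in one class, then $g=W_lW_k^{-1}$ has $g_{12}=0$ and $|g_{13}|\le1/N$. So the first row of $W_l$ is a multiple of the first row of $W_k$, up to $O(1/N)$.

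The last entry of the first row of $W_k$ has modulus at least $1/2$, and the ratio of the first entry to the last is $-[0;a_{k+1},a_{k+2},\dots]$. Hence, within one class, these tails differ by $O(1/N)$. Distinct blocks of length $\ell$ confine the tails to non-overlapping intervals of length $\gg(c/2)^{2\ell}$. If $N=\lceil(2/c)^{2\ell}\rceil$, each class therefore accounts for $O(1)$ blocks.
\end{proof}

\subsection{The mixed problem with several numbers}

Let $p$ be a prime. It is conjectured in \cite{BHV} that, once $m$ is large enough,
\begin{equation}\label{mixed}
\liminf_{n\to\infty}n\,|n|_p\,\|n\alpha_1\|\cdots\|n\alpha_m\|=0
\end{equation}
for all real $\alpha_1,\dots,\alpha_m$.

\begin{corollary}
If $m\ge2$ and \eqref{mixed} fails, then the number of distinct blocks of length $\ell$ in the base $p$ expansion of each $\alpha_i$ is at most \eqref{complexity}.
\end{corollary}

\begin{proof}
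Let $c>0$ be the infimum of the expression in \eqref{mixed}, and take $j\ne i$. Replacing $n$ by $p^kn$ shows that $(\{p^k\alpha_i\},\{p^k\alpha_j\})\in\E(c,N)$ for all $k\ge0$ and all $N$. Apply Theorem \ref{T2} with $N=p^\ell$.
\end{proof}

Corollary \ref{cf} gives the same bound for the continued fraction of each $\alpha_i$.

\subsection{Finite statements}

Because Theorem \ref{T2} is uniform, we can remove the exceptional set altogether by allowing a multiplier from a small set. This set needs no arithmetic structure.

\begin{corollary}
For every $\theta>0$ there is a $\lambda>0$ such that the following holds for all large $N$. Let $\mathcal D\subset\{1,\dots,N\}$ have at least $\exp((\log N)^\theta)$ elements. Then for all real $\alpha$ and $\beta$ there are $d\in\mathcal D$ and $1\le n\le N^3$ with
$$n\,\|nd\alpha\|\,\|n\beta\|<(\log N)^{-\lambda}.$$
\end{corollary}

\begin{proof}
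Take $\lambda$ as in Section \ref{deduce}. If the conclusion fails, then all the points $(\{d\alpha\},\{\beta\})$ lie in $\E((\log N)^{-\lambda},N^3)$. By Theorem \ref{T2}, two multipliers $d\ne d'$ give points in the same square of side $N^{-3}$. But then $n=|d-d'|$ satisfies $n\|nd\alpha\|\le1/N$, a contradiction.
\end{proof}

Theorem \ref{T2} also applies to the discrete form of Littlewood's Conjecture, studied by Shkredov \cite{Shkredov} and Illarionov \cite{Illarionov}. Take $N=q-1$, with $\theta$ and $\lambda$ as above. For large $q$, at most $\exp((\log q)^\theta)$ pairs of residues $(a,a')$ modulo $q$ satisfy
$$n\,\|na/q\|\,\|na'/q\|\ge(\log q)^{-\lambda}\qquad(1\le n<q).$$

\subsection{Open problems}

Littlewood's Conjecture itself remains open, and our bound does not reach the logarithmic gauges of \cite{BPZ}. The exponent $4/5$ comes from the four nested scales in \eqref{scales}, and we have no reason to think it sharp.

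\medskip\noindent\textbf{Problem 1.} For fixed $c$, is $\E(c,N)$ covered by $(\log N)^{O(1)}$ squares of side $1/N$?

\medskip
In Theorem \ref{T1}, our $\lambda$ is a small multiple of $\theta^2$. By \cite{Badziahin}, no $\theta<1$ is possible when $\lambda>1$.

\medskip\noindent\textbf{Problem 2.} For every $\lambda<1$, does the conclusion of Theorem \ref{T1} hold with some $\theta<1$?

\medskip
Finally, the proof does not apply to \eqref{mixed} with $m=1$, which is the de Mathan--Teuli\'e Conjecture. There the two families of lines belong to the real and the $p$-adic place. The corresponding root groups commute, so the argument of Lemma \ref{crossing} has no analogue.

\medskip\noindent\textbf{Problem 3.} Prove the analogue of Theorem \ref{T1} for $n\,|n|_p\,\|n\alpha\|$.

\begin{thebibliography}{99}

\bibitem{Badziahin} D. Badziahin, \emph{On multiplicatively badly approximable numbers}, Mathematika 59 (2013), 31--55.

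\bibitem{BPZ} D. Badziahin, V. Pavlenkov and E. Zorin, \emph{Positive logarithmic Hausdorff measures of exceptional sets for the $p$-adic and $t$-adic Littlewood conjectures}, arXiv:2608.22078.

\bibitem{BV} D. Badziahin and S. Velani, \emph{Multiplicatively badly approximable numbers and generalised Cantor sets}, Adv. Math. 228 (2011), 2766--2796.

\bibitem{BHV} Y. Bugeaud, A. Haynes and S. Velani, \emph{Metric considerations concerning the mixed Littlewood conjecture}, Int. J. Number Theory 7 (2011), 593--609.

\bibitem{Chepoi} V. Chepoi, \emph{Graphs of some CAT(0) complexes}, Adv. in Appl. Math. 24 (2000), 125--179.

\bibitem{CT} T. M. Cover and J. A. Thomas, \emph{Elements of Information Theory}, 2nd ed., Wiley, 2006.

\bibitem{EKa} M. Einsiedler and A. Katok, \emph{Invariant measures on $G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003), 1184--1221.

\bibitem{EKL} M. Einsiedler, A. Katok and E. Lindenstrauss, \emph{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math. (2) 164 (2006), 513--560.

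\bibitem{EKl} M. Einsiedler and D. Kleinbock, \emph{Measure rigidity and $p$-adic Littlewood-type problems}, Compos. Math. 143 (2007), 689--702.

\bibitem{Gallagher} P. Gallagher, \emph{Metric simultaneous Diophantine approximation}, J. London Math. Soc. 37 (1962), 387--390.

\bibitem{Illarionov} A. A. Illarionov, \emph{On the cardinality of the exception set in Littlewood's discrete conjecture}, arXiv:2609.08724.

\bibitem{JS} T. Januszkiewicz and J. \'Swi\c{a}tkowski, \emph{Simplicial nonpositive curvature}, Publ. Math. Inst. Hautes \'Etudes Sci. 104 (2006), 1--85.

\bibitem{MT} B. de Mathan and O. Teuli\'e, \emph{Probl\`emes diophantiens simultan\'es}, Monatsh. Math. 143 (2004), 229--245.

\bibitem{Shkredov} I. D. Shkredov, \emph{On the exceptional set in Littlewood's discrete conjecture}, Bull. London Math. Soc.

\bibitem{Usuki} S. Usuki, \emph{An improvement of the lower bound of the number of integers in Littlewood's conjecture}, arXiv:2401.05027.

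\end{thebibliography}

\end{document}
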